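# Ricci pinching: the sharp decay rate in dimension three and counterexamples in all higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Hamilton's pinching conjecture, now a theorem, says that a complete 3-manifold with Ric ≥ εRg ≥ 0 for a constant ε > 0 is flat or compact. We show that ε may be replaced by a positive nonincreasing function ε(r) of the distance to a point exactly when ∫^∞ ε(r) dr/r = ∞. No curvature bound or volume growth is assumed. We also construct, in every dimension n ≥ 4, a complete noncompact manifold with Ric ≥ εRg > 0 for a constant ε > 0. This disproves the Hamilton–Ni conjecture.

## 1. Introduction

Manifolds are connected. We write R for the scalar curvature and Ric_min for the least Ricci eigenvalue. A metric is *Ricci pinched* if Ric ≥ εRg ≥ 0 for a constant ε > 0.

### Previous results

Hamilton conjectured that a complete Ricci pinched 3-manifold is flat or compact. For bounded curvature, this was proved by Chen–Zhu [CZ] when sec ≥ 0, by Lott [Lo] when sec ≥ −A/d(p,·)², and by Deruelle–Schulze–Simon [DSS] in general. Lee–Topping [LT] removed the curvature bound. Other proofs [HK, BMOP, BLOP] assume superquadratic volume growth. All these results use a constant ε.

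In higher dimensions, Deruelle–Lee–Schulze–Simon–Topping [DLSST] proved that PIC1 pinched manifolds are flat or compact. The Hamilton–Ni conjecture (see [Ni, DJ]) asserts that a complete Ricci pinched manifold of dimension n ≥ 3 is Ricci-flat or compact. Deng–Ji [DJ] proved it for Kähler manifolds. Liu–Ni [LN] allow logarithmic decay of the pinching on Kähler manifolds, assuming Euclidean volume growth and an additional curvature condition.

### New results

**Theorem 1.** *Let ε: [0,∞) → (0,1/3] be nonincreasing.*

*(a) Suppose ∫₁^∞ ε(r) dr/r = ∞. If (M³,g) is complete, p ∈ M, and*

$$\mathrm{Ric}\ \ge\ \varepsilon(d(p,\cdot))\,R\,g\ \ge\ 0,$$

*then M is flat or compact.*

*(b) Suppose the integral is finite. Then ℝ³ has a complete metric of positive sectional curvature that satisfies this inequality outside a compact set. It satisfies it everywhere after ε is multiplied by a positive constant.*

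For example, ε(r) ∼ 1/(log r · log log r) is allowed in (a). Part (a) follows from an estimate that involves no pinching hypothesis. Put

$$d=d(p,\cdot),\quad B_r=B(p,r),\quad A_r=\{r\le d<5r\},\quad V(x,s)=\operatorname{vol}B(x,s),\quad \theta=\lim_{r\to\infty}\frac{V(p,r)}{\frac43\pi r^3}.$$

When Ric ≥ 0, Laplacian comparison gives Δ(1/d) = μ − 4πδ_p for a measure μ ≥ 0. For almost every r we have μ(B_r) = 4π − r⁻²∂_rV(p,r), so μ(M) = 4π(1−θ). Hence δ(r) := μ(A_r) satisfies

$$\delta(r)\to0,\qquad \int_0^\infty\delta(r)\,\frac{dr}{r}=4\pi(1-\theta)\log 5. \tag{1}$$

**Theorem 2.** *There are absolute constants c, C > 0 with the following property. Let g be a complete nonflat metric on ℝ³ with Ric ≥ 0, so that θ < 1. For all sufficiently large r, the set*

$$E_r=\Big\{x\in A_r:\ \mathrm{Ric}_{\min}(x)\le \frac{C\,\delta(r)}{1-\theta}\,R(x)\Big\}$$

*satisfies ∫_{E_r} R ≥ c(1−θ)r.*

This has two further consequences for complete metrics on ℝ³ with Ric ≥ 0.

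- If g is uniformly Ricci pinched on some sequence of annuli A_{r_k} with r_k → ∞, however sparse, then g is flat.
- If liminf r²V(p,r)⁻¹∫_{B_r} R < ∞, then θ > 0. Chan–Lee–Li [CLL] proved this, with limsup, under sec ≥ 0. In that setting the sharp constant in the growth of ∫_{B_r} R is known [CLL, Hu]. Our constant is not sharp.

In higher dimensions even uniform pinching does not suffice.

**Theorem 3.** *For every n ≥ 4 and 0 < γ < 1/(n−1) there is a complete noncompact n-manifold with Ric > 0 which, outside a compact set, is a warped product dt² + t^{2γ}h over a flat torus (T^{n−1},h). It is Ricci pinched, and its curvature tensor decays quadratically.*

So the Hamilton–Ni conjecture fails for every n ≥ 4, even under Lott's curvature decay hypothesis.

### Methods

We combine a monotone quantity with Gauss–Bonnet on level sets, as in [HK, BMOP]. The main difficulty is the collapsed case θ = 0, where we must show that the level sets are spheres rather than tori. As in [Lo], we follow a short loop across scales, but we do so along a ray in the fixed metric. For Theorem 3 we glue together n−2 periodic Schwarzschild solutions.

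## 2. Quoted results

We use standard analysis under Ric ≥ 0: volume comparison, the Cheng–Yau and Li–Yau estimates, and the Poincaré and mean value inequalities. We also use the following results.

**(F1)** [Li] A complete noncompact 3-manifold with Ric ≥ 0 is diffeomorphic to ℝ³, or its universal cover splits off a line.

**(F2)** [MT, Theorems 1.1 and 1.5], building on work of Simon–Topping. Let (M_i³,x_i) be complete, with Ric ≥ 0 and V(x_i,1) ≥ v > 0. A subsequence converges in the pointed Gromov–Hausdorff sense to a space Y that is a topological 3-manifold. The convergence is realized by embeddings of exhausting balls of Y into M_i. Their additive distortion tends to zero on bounded sets, and their images eventually contain each ball of fixed radius about x_i.

In particular, loops of diameter o(1) at bounded distance from x_i contract in balls of radius o(1). Volumes of balls converge [Co1].

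**(F3)** [CC] If Y contains a line, then Y = ℝ × X along that line. Also, suppose h_i are harmonic on exhausting balls, with h_i(x_i) = 0 and locally uniformly bounded gradients. If |∇h_i| → 1 and ∇²h_i → 0 in mean square on every fixed ball, then Y = ℝ × X and h_i subconverges locally uniformly to the ℝ-coordinate.

The factor X is an Alexandrov surface of curvature ≥ 0 [Gi, LS]. By (F2) it has no boundary, and it is orientable if the M_i are. In that case X is simply connected, a flat cylinder, or a flat torus.

**(F4)** [BZ, §2] A Riemannian disc with area A, boundary length L and Gauss curvature K satisfies L² ≥ 2(2π − ∫K₊)A.

**(F5)** [Pe]; see also [RW]. Glue two manifolds with Ric > 0 along an isometry of compact boundary components. If the sum of the outward second fundamental forms is positive definite, the metric can be smoothed in an arbitrarily small neighbourhood of the seam, keeping Ric > 0.

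In Sections 3–5, M is diffeomorphic to ℝ³, complete and nonflat, with Ric ≥ 0. Homology has ℤ/2 coefficients. Constants c and C are absolute, and o(1) refers to r → ∞.

## 3. Harmonic level sets

Put

$$F=\{x:\operatorname{dist}(x,M\setminus B_{5r})\le r\},\qquad U=M\setminus(\overline{B}_r\cup F).$$

The closure of U lies in A_r. Since U satisfies an exterior ball condition, there is a function G, continuous away from p, that equals r/d outside U and is harmonic in U. Write

$$Z_t=\{G=t\},\qquad I=[\tfrac12,\tfrac23],\qquad J=[\tfrac25,\tfrac34],\qquad Q=|\nabla G|/G.$$

On a regular level set, let ν = −∇G/|∇G|, let H = div ν, and let Å be the trace-free second fundamental form.

**Lemma 4.** *We have |∇G| ≤ C₀/r on {1/3 ≤ G ≤ 5/6}, with C₀ absolute. Moreover,*

$$\int_J e(t)\,dt\le C\delta(r),\qquad e(t):=\int_{Z_t}\Big(|Å|^2+\mathrm{Ric}(\nu,\nu)+(H-2Q)^2+\big|Q^2-r^{-1}|\nabla G|\big|\Big), \tag{2}$$

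$$r^{-1}\int_{Z_t}|\nabla G|=4\pi\theta+o(1)\quad\text{uniformly for regular }t\in J, \tag{3}$$

$$\eta:=\int_{\{G\in J,\ \nabla G\ne0\}}\frac{|\nabla^2G|^2}{|\nabla G|}\ \le\ C\,\frac{V(p,5r)}{r^3}. \tag{4}$$

*Proof.* The statements are scale invariant, so take r = 1.

*Gradient bound.* On U we have 1/d ≤ G ≤ 1, and on F we have G ≤ 1/4. For y ∉ B₅, the function 5/4 − 1/d(y,·) is superharmonic on U and dominates G on ∂U. Hence

$$G\le \tfrac54-1/\operatorname{dist}(\cdot,M\setminus B_5)\quad\text{on }U.$$

So {1/3 ≤ G ≤ 5/6} lies in U, at distance at least 1/11 from ∂U. The Cheng–Yau estimate gives the bound.

*Comparison with 1/d.* Let w = G − 1/d ≥ 0. The harmonic replacement G is subharmonic away from p, so ΔG = μ′ − 4πδ_p with μ′ ≥ 0. The measure Δw = μ′ − μ is supported in A₁ and has total mass zero. Thus μ′(A₁) = δ and ‖Δw‖ ≤ 2δ.

The flux in (3) equals 4π − μ′({G > t}). It differs from 4π − μ(B₁) by at most δ, which proves (3).

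Since Δd⁻² ≥ 2d⁻⁴ away from p,

$$c\int w\le\int w\,\Delta d^{-2}=\int d^{-2}\Delta w\le2\delta .$$

For the heat semigroup P_τ and a finite measure m, the Li–Yau estimate gives ‖∇P_τm‖₁ ≤ Cτ^{−1/2}‖m‖. From w = P₁w − ∫₀¹P_τΔw dτ we get ‖∇w‖₁ ≤ Cδ. Since |∇(1/d)| = d⁻² almost everywhere,

$$\int_U\big||\nabla G|-G^2\big|\le\int(|\nabla w|+2w)\le C\delta. \tag{5}$$

*Bochner formulas.* The function f = −log G satisfies Δf = |∇f|² = Q², and so ∂_νQ = Q² − HQ. Where Q > 0, Bochner's formula gives (compare [Co2])

$$\Delta Q=Q\Big(|Å|^2+\mathrm{Ric}(\nu,\nu)+\tfrac12(H-2Q)^2\Big)+\frac{|\nabla^{\top}Q|^2}{Q}.$$

In particular Q is subharmonic on all of U.

Let φ = χ(G), where χ is a fixed cutoff supported in (1/3,5/6) and equal to 1 on J. Then |Δφ| = |χ″||∇G|² ≤ C. By (5),

$$\int\varphi\,\Delta Q=\int(Q-G)\Delta\varphi\le C\delta.$$

The coarea formula now bounds the first three terms of (2). The fourth is bounded by (5) and the coarea formula.

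Finally, |∇G| is subharmonic, and the refined Kato inequality gives Δ|∇G| ≥ |∇²G|²/(3|∇G|) where ∇G ≠ 0. Testing against φ gives (4). ∎

By Chebyshev's inequality and Sard's theorem, every t ∈ I outside a set of measure |I|/10 satisfies

**(G1)** t is a regular value and e(t) ≤ Cδ(r).

For such t, (3) gives ∫_{Z_t} H² = 16πθ + o(1). We will combine this with the Gauss equation

$$2K=R-2\,\mathrm{Ric}(\nu,\nu)-|Å|^2+\tfrac12H^2. \tag{6}$$

For t ∈ J, let O_t be the unbounded component of {G < t}, and let Σ_t = ∂O_t. The set {G > t} is connected by the maximum principle. For regular t it adjoins every component of Z_t, and each of these components separates ℝ³. So there is only one outermost component. That is, **Σ_t is connected**.

## 4. Short loops along a ray

**Lemma 5.** *No pointed limit of rescalings of M as in (F2) is a product ℝ × T².*

*Proof.* Suppose otherwise, and normalize diam T² = 1. Embed [−100,100] × T² in a rescaling of M with very small distortion. The central torus T bounds a compact set N, which we may assume contains the negative half of this neck.

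Take simple loops a, b in T meeting once, and let a⁻, b⁻ be their push-offs into N. The linking numbers lk(a⁻,b) and lk(b⁻,a) have different parities. Sliding along the neck, we obtain a smooth knot Γ ⊂ N with dist(Γ,T) ≥ 40 that has odd linking number with a loop in T.

Fix x ∈ T, so that T ⊂ B(x,2). Every loop in B(x,2) is homologous in B(x,3) to a sum of loops at x of length at most 5. One of these short loops has odd linking number with Γ.

Let M̂ be the metric completion of the double cover of M∖Γ defined by linking number mod 2. It is a proper length space, and it is smooth with Ric ≥ 0 away from the branch locus Γ̂. The cover is trivial outside a compact set, so M̂ has two ends and contains a line.

The preimage T̂ of T has diameter at most 9. A line meeting Γ̂ would cross T̂ both before and after doing so, at parameters at least 80 apart. Hence *no line meets Γ̂*.

We now follow the proof of the splitting theorem. For a line c, put b_±(y) = lim_{s→∞}(d(y,c(±s)) − s). Then b₊ + b₋ ≥ 0, and its zero set W is closed and nonempty.

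From every point there are rays along which b₊, respectively b₋, decreases at unit speed. At y ∈ W, any two such rays form a line, so they miss Γ̂. Since Γ̂ is compact, such rays from points near y also miss Γ̂. Laplacian comparison along them shows that b₊ and b₋ are superharmonic near y in the barrier sense.

By the strong maximum principle W is open, so W = M̂. But W misses Γ̂, a contradiction. ∎

Fix a unit speed ray σ from p. Let α > 0 be a small absolute constant, to be restricted here and in (G4) below. Call a pair (s,λ) *admissible* if

$$\alpha\lambda^3\le V(\sigma(s),\lambda)\le 9\alpha\lambda^3 .$$

Consider admissible pairs with s_i/λ_i → ∞. Any limit Y of (M,λ_i⁻²g,σ(s_i)) splits along the limit of σ. By (F3), Lemma 5 and volume convergence, for α small,

$$Y\text{ is simply connected, or }Y=\mathbb R^2\times S^1\text{ is flat with circle length}<\tfrac1{10}. \tag{7}$$

**Lemma 6.** *There is Λ ≥ 2 with the following property. If (s,λ) is admissible and s ≥ Λλ, then for either sign, every 1-cycle in B(σ(s),λ) is homologous in B(σ(s),Λλ) to a cycle in B(σ(s±λ),λ/2).*

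*Proof.* Otherwise take counterexamples with Λ = i, and pass to a limit Y as in (7). Every cycle in Y is homologous to zero or to the circle through any prescribed point.

For cycles in a fixed compact set, these homologies can be taken in a fixed larger compact set. Indeed, a compact subset of a manifold has finitely generated image in the homology of any neighbourhood. Transferring the homologies by (F2) gives a contradiction. ∎

**Lemma 7.** *Suppose θ = 0 and 0 < κ ≤ 1/10. There is a κ-Lipschitz function ρ: [0,∞) → (0,∞) such that ρ(s) = o(s) and (s,ρ(s)) is admissible for all large s.*

*Proof.* Put

$$\rho_0(s)=\sup\{\lambda: V(\sigma(s),\lambda)\ge\alpha\lambda^3\},\qquad \rho(s)=\inf_{s'\ge0}\big(\rho_0(s')+\kappa|s-s'|\big).$$

The function ρ₀ has positive lower bounds on compact sets, and ρ₀(s) = o(s) because θ = 0. Thus 0 < ρ ≤ ρ₀, and volume comparison gives the lower volume bound.

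Choose s′ with ρ₀(s′) + κ|s−s′| ≤ 2ρ(s). Then V(σ(s′),2ρ(s)) ≤ 8αρ(s)³. At scale ρ(s), the points σ(s) and σ(s′) stay a bounded distance apart. In any limit as s → ∞ they differ by a translation of the ℝ factor. Volume convergence gives V(σ(s),2ρ(s)) ≤ 9αρ(s)³ for large s. ∎

## 5. In the collapsed case the level sets are spheres

**Proposition 8.** *If θ = 0 and r is large, there is a set of t ∈ I of measure at least |I|/2 on which (G1) holds and Σ_t is a sphere.*

### Step 1. Choice of levels

For t ∈ J, let s₁(t) = inf{s : σ(s) ∈ O_t} and s₂(t) = sup{s : σ(s) ∉ O_t}. Both are nonincreasing with values in [r,5r], and σ(s_k(t)) ∈ Σ_t.

Apply the Hardy–Littlewood maximal inequality to three measures on J: the push-forward under G of the integrand in (4), and the measures −ds₁ and −ds₂. Outside a subset of I of measure 3|I|/10 we obtain, with C₁ absolute:

**(G2)** For all τ > 0, the integral of |∇²G|²/|∇G| over {G ∈ J, |G−t| ≤ τ, ∇G ≠ 0} is at most C₁ητ.

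**(G3)** |s_k(t′) − s_k(t)| ≤ C₁r|t′−t| for all t′ ∈ J and k = 1, 2.

Since θ = 0, we have η = o(1).

Write s_k = s_k(t). Condition (G3) implies, with c₀ > 0 absolute,

$$\operatorname{dist}(\sigma(s),\Sigma_t)\ge c_0(s_1-s)\ \ (s<s_1),\qquad \operatorname{dist}(\sigma(s),\Sigma_t)\ge c_0(s-s_2)\ \ (s>s_2). \tag{8}$$

To see this, let c₁ = min(1/100, 1/(2C₁)). For s < s₁, put t′ = t + c₁(s₁−s)/r ∈ J. Then s₁(t′) > s, so σ(s) ∉ O_{t′}, whereas Σ_t ⊂ O_{t′}. Any path from Σ_t to σ(s) therefore meets Z_{t′}, and has length at least r(t′−t)/C₀. The case s₂ < s ≤ 6r is symmetric. For s ≥ 6r the distance is at least s − 5r ≥ s/6.

Now set

$$L=\frac{4C_0\Lambda}{c_0},\qquad \kappa=\min\Big(\frac1{10},\ \frac{c_0}{2\Lambda},\ \frac1{2C_1L}\Big),$$

and take ρ from Lemma 7. Outside a further subset of I of measure |I|/10 we have

**(G4)** area(Z_t ∩ B(σ(s),ρ(s))) < (π/2)ρ(s)² for all s ∈ [r,5r].

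Indeed, cover [r,5r] by consecutive intervals [a_j, a_j+ρ_j], where ρ_j = ρ(a_j) and ∑ρ_j ≤ 5r. By the coarea formula and admissibility,

$$\int_I\operatorname{area}\big(Z_t\cap B(\sigma(a_j),3\rho_j)\big)\,dt\le C\alpha\rho_j^3/r.$$

So the set of t for which one of these areas exceeds ρ_j² has measure at most 5Cα. This is at most |I|/10 if α is small, and this restriction on α does not involve Λ or κ. For s in the j-th interval, B(σ(s),ρ(s)) ⊂ B(σ(a_j),3ρ_j) and ρ(s) ≥ 0.9ρ_j. This gives (G4).

The levels satisfying (G1)–(G4) have measure at least |I|/2. For them, (6) gives ∫_{Σ_t} K₋ = o(1). So Σ_t is either a sphere, or a torus with ∫K₊ = ∫K₋ = o(1).

**Suppose that tori occur along a sequence r → ∞.** We drop the sequence index, write Σ = Σ_t and Z = Z_t, and pass to subsequences freely. Put x_k = σ(s_k). In Steps 2–4, x is either x₁ or x₂, and ρ is the corresponding number ρ(s_k) = o(r).

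### Step 2. Splitting at every small scale

The idea of selecting levels that are good at all scales comes from the slicing theorem of Cheeger–Naber [CN]; see also [BPS].

*Claim.* Along the sequence, choose any z ∈ Z ∩ B(x,10ρ) and 0 < λ ≤ ρ. Put m(s) = sup_{B(z,s)}|∇G|. Then (M,λ⁻²g,z) subconverges as in (F2) to a product ℝ × X, and (G−t)/(λm(λ)) converges to its ℝ-coordinate h. Consequently dist(·,Z)/λ converges to |h|.

*Proof.* Fix any L′ > 2(10+C₁). For s ≤ L′ρ we have V(z,s) ≥ α(s/L′)³. On B(z,s) we have G ∈ J and |G−t| ≤ s·m(s). Since ∇²G = 0 almost everywhere on {∇G = 0}, (G2) gives

$$\frac{s^2}{V(z,s)}\int_{B(z,s)}|\nabla^2G|^2\le \frac{C_1\eta\, s^3m(s)^2}{V(z,s)}=o(1)\,m(s)^2, \tag{9}$$

uniformly in z and s.

By the Poincaré inequality, |∇G| differs from its average k on B(z,s) by o(1)m(s) in mean square. Volume doubling then gives m(s/4) ≥ k − o(1)m(s). The mean value inequality for the subharmonic function (|∇G|−k)₊ gives m(s/2) ≤ k + o(1)m(s). Hence

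$$m(s/2)-m(s/4)\le o(1)\,m(s). \tag{10}$$

By (G3), there is a point within C₁ρ of x where G = t + ρ/r. So m(L′ρ/2) ≥ 1/(C₁r), while m(L′ρ) ≤ C₀/r. Starting from this bounded ratio, induction on j using (10) gives

$$m(2^{-j}L'\rho)\,/\,m(2^{-j-1}L'\rho)\to1\quad\text{uniformly in }j\ge1.$$

Since m is monotone and L′ is arbitrary, m(Aλ)/m(λ) → 1 for each fixed A > 0. Together with (9) and the Poincaré estimate, this verifies the hypotheses of (F3). Finally, h changes sign at each of its zeros, so Z converges to {h = 0}. ∎

### Step 3. Pushing loops away from Z

Put D = dist(·,Z). Let β be a smooth loop in Σ ∩ B(x,5ρ).

*Claim.* Either small normal push-off of β is homotopic in M∖Z to a loop in B(x,8ρ) ∩ {D ≥ ρ/2}.

*Proof.* Begin with the push-off at distance λ = 2^{−j}ρ, with j so large that D = λ along it. We show how to double λ as long as λ ≤ ρ/2.

Suppose a loop in B(x,8ρ) satisfies |D−λ| ≤ λ/10. For each point y on it, choose y′ maximizing D on the closed ball of radius 2λ − D(y) about y. Join y to y′ by a minimizing geodesic c_y.

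In any limit given by Step 2, c_y becomes the unique vertical segment from y to {|h| = 2} that stays on the same side of {h = 0}. Step 2 applies to arbitrary choices of centres and scales, so the following hold uniformly in y and λ:

- D(y′) = (2+o(1))λ;
- D ≥ 0.8λ along c_y;
- if d(y₁,y₂) = o(λ), then c_{y₁} and c_{y₂} remain o(λ) apart.

Subdivide the loop into arcs of diameter o(λ). Subdivide the geodesics c_y at consecutive vertices equally finely, and join corresponding points by short geodesics. Each cell of the resulting grid is bounded by a loop of diameter o(λ). By (F2), this loop contracts in a ball of radius λ/2, which misses Z.

We obtain a homotopy in M∖Z to a loop with |D−2λ| ≤ 2λ/10, lying within 2λ of the previous loop. Iterate until λ = ρ. The total displacement is less than 3ρ, so all the loops stay in B(x,8ρ). ∎

### Step 4. The loops bound

*Claim.* If x = x₁, the inner push-off of β is null-homologous in M∖Σ. If x = x₂, the outer push-off is null-homologous in M∖Σ.

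*Proof.* Let x = x₁, and put s′ = s₁(t+Lρ/r) and y = σ(s′). The gradient bound and (G3) give

$$4\Lambda\rho/c_0\le s_1-s'\le C_1L\rho .$$

In particular ρ(s′) ≥ ρ/2.

Consider the limit Y at x at scale ρ. It satisfies (7) and carries the coordinate h of Step 2, with h(y) ≥ L/C₀ > 0. The half-space {h > 0} is either simply connected or the product of a half-plane with the short circle. As in Lemma 6, (F2) shows that the loop from Step 3 is homologous in {G > t} to a cycle in B(y,ρ/10) ⊂ B(σ(s′),ρ(s′)).

For every s ≤ s′,

$$\Lambda\rho(s)\le\Lambda\rho+\Lambda\kappa(s_1-s)\le\tfrac34c_0(s_1-s).$$

By (8), the ball B(σ(s),Λρ(s)) misses Σ. We may therefore apply Lemma 6 repeatedly, replacing s by s − ρ(s). This iteration is possible because ρ(s±ρ(s)) ≥ ρ(s)/2.

After finitely many steps the cycle lies in a fixed compact set, independent of r. It bounds in a fixed topological ball. For large r this ball lies in B_r, so it misses Σ.

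For x = x₂, use s′ = s₂(t−Lρ/r) and the half-space {h < 0}, and move forward along σ. Since ρ(s) = o(s), the cycle eventually lies outside a standard ball in ℝ³ containing Σ. It bounds in the complement of that ball. ∎

### Step 5. The contradiction

For k = 1, 2, the intrinsic ball in Σ of radius ρ(s_k) about x_k contains an essential simple loop β_k.

Indeed, suppose it does not. Then each smooth domain in this ball is covered by the discs bounded by its boundary curves, since otherwise it would contain a punctured torus. As ∫K₊ ≤ π, (F4) shows that every such domain satisfies (perimeter)² ≥ 2π·area. Integrating over concentric balls shows that the ball has area at least (π/2)ρ(s_k)². This contradicts (G4).

Let N be the compact region bounded by Σ. Since H₂(ℝ³) = 0, the Mayer–Vietoris map

$$H_1(\Sigma)\to H_1(N)\oplus H_1(\overline{O_t})$$

is injective. Each β_k is nonzero in H₁(Σ). By Step 4, β₁ vanishes in the first summand and β₂ vanishes in the second.

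If the two loops are disjoint, they are homologous in the torus Σ, which contradicts injectivity.

If they meet, then s₂ − s₁ ≤ ρ(s₁) + ρ(s₂). The Lipschitz bound gives ρ(s₂) ≤ (11/9)ρ(s₁), so β₂ ⊂ B(x₁,5ρ(s₁)). By Step 4, β₂ then vanishes in both summands, again a contradiction.

This proves Proposition 8. ∎

## 6. Proofs of Theorems 1 and 2

**Proof of Theorem 2.** We first show that, for large r, there is a set of t ∈ I of measure at least |I|/2 on which

$$\int_{Z_t}\mathrm{Ric}_{\min}\le C_2\,\delta(r),\qquad \int_{Z_t}R\ge4\pi(1-\theta), \tag{11}$$

with C₂ absolute. The first inequality follows from (G1).

Suppose θ > 0. For t satisfying (G1), equation (6) and Gauss–Bonnet give

$$\int_{Z_t}R=4\pi\chi(Z_t)-8\pi\theta+o(1).$$

The left side is nonnegative and χ(Z_t) is even. So χ(Z_t) ≥ 2, and (11) follows.

Suppose θ = 0. For the levels in Proposition 8, the same computation on the sphere Σ_t gives ∫_{Z_t} R ≥ ∫_{Σ_t} R = 8π + o(1). So (11) holds here too.

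Take C = C₂ in the definition of E_r. If δ(r) > 0, the first inequality in (11) gives ∫_{Z_t∖E_r} R ≤ 1−θ. If δ(r) = 0, it gives Z_t ⊂ E_r. In both cases ∫_{Z_t∩E_r} R ≥ 2π(1−θ). The coarea formula and |∇G| ≤ C₀/r finish the proof. ∎

**Proof of Theorem 1(a).** Let M be noncompact. If its universal cover splits off a line, then Ric_min ≡ 0. Hence R ≡ 0 and M is flat.

Otherwise M is diffeomorphic to ℝ³ by (F1). If it is not flat, then for large r the set E_r contains a point where R > 0. At that point the hypothesis gives

$$\varepsilon(5r)\le C\delta(r)/(1-\theta).$$

By (1), this contradicts the divergence of the integral. ∎

**Proof of Theorem 1(b).** By averaging, choose a smooth function e on [1,∞) with 2ε(r) ≤ e(r) ≤ 2ε(r/2). Then e → 0. Choose f with f = sin r near 0, f″ < 0 on (0,∞), and

$$f'(r)=\tfrac12+\int_r^\infty e(s)\,\frac{ds}{s}\quad\text{for large }r.$$

The metric dr² + f²g_{S²} is complete and has positive sectional curvature. As r → ∞,

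$$\mathrm{Ric}_{\min}=-\frac{2f''}{f}\sim\frac{4e(r)}{r^2},\qquad R=-\frac{4f''}{f}+\frac{2(1-f'^2)}{f^2}\sim\frac6{r^2}.$$

So Ric_min/R ≥ ε(r) for large r. On the remaining compact set this ratio has a positive lower bound. ∎

## 7. Proof of Theorem 3

Notation in this section is independent of the preceding sections. It suffices to prove the following.

**Proposition 9.** *For every n ≥ 4 there is a compact n-manifold with Ric > 0 whose boundary is a strictly convex flat torus (T^{n−1},h).*

Given this, attach the end dt² + (t/t₀)^{2γ}h, t ≥ t₀. Its Ricci eigenvalues are

$$(n-1)\gamma(1-\gamma)\,t^{-2}\qquad\text{and}\qquad\gamma\big(1-(n-1)\gamma\big)\,t^{-2}.$$

They are positive and have constant ratio, and the sectional curvatures are O(t⁻²). The boundary of the end has principal curvatures −γ/t₀, so (F5) applies for large t₀. The resulting metric is pinched on the end. It is pinched on the remaining compact set because Ric > 0 there. This proves Theorem 3.

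The construction uses a Ricci-flat block in which one circle expands at rate a and another contracts at rate a − a². In a cyclic arrangement of such blocks, each circle plays each role once. Every circle is then left with a net expansion rate a² > 0.

Throughout, a > 0 is small, and constants depend only on n.

### 7.1. The block

We use the Riemannian form of the periodic Schwarzschild solution of Myers [My] and Korotkin–Nicolai [KN]. We give its construction because we need estimates uniform in a.

Let U(ρ,z) be an axisymmetric harmonic function on a domain in Euclidean 3-space, and let

$$dk=\rho(U_\rho^2-U_z^2)\,d\rho+2\rho U_\rho U_z\,dz. \tag{12}$$

By Weyl's classical calculation, the right side is closed, and the metric

$$g_W=e^{2U}d\tau^2+e^{-2U}\big(e^{2k}(d\rho^2+dz^2)+\rho^2d\phi^2\big)$$

is Ricci-flat for ρ > 0.

On ℝ² × (ℝ/ℤ), let

$$\Gamma=\log\rho-2\sum_{j\ge1}K_0(2\pi j\rho)\cos(2\pi jz),$$

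where K₀ is the modified Bessel function. Then ΔΓ = 2πδ₀. Put m = a/2 and

$$U(\rho,z)=\int_{-m}^{m}\Gamma(\rho,z-\zeta)\,d\zeta .$$

Since k_z is periodic and odd in z, the function k is periodic. It is constant on the axis segment ρ = 0, m < z < 1−m, and we normalize it to vanish there. Integrating (12) along z = 1/2 and then in z gives, for ρ ≥ 1,

$$U=a\log\rho+O(e^{-\rho}),\qquad k=a^2\log\rho+k_\infty+O(e^{-\rho}),\qquad k_\infty=O(a^2). \tag{13}$$

The error bounds also hold for derivatives, uniformly in a.

*Smoothness at ρ = 0* (compare [GH]). On the axis segment, U and k are smooth functions of (ρ²,z), and k = 0 at ρ = 0. So g_W is smooth there if φ has period 2π.

Near the remaining segment |z| ≤ m, use coordinates x ≥ 1, |y| ≤ 1 with

$$P:=\rho^2=m^2(x^2-1)(1-y^2),\qquad z=mxy.$$

Subtract the Schwarzschild potentials by writing

$$U=\tfrac12\log\frac{x-1}{x+1}+E,\qquad k=\tfrac12\log\frac{x^2-1}{x^2-y^2}+F.$$

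The function Γ + ½(ρ²+z²)^{−1/2} is harmonic for |z| < 1. Hence, near the segment, E is a smooth function of (P,z), even in z, and E = O(a). Equation (12) becomes

$$dF=4m^2(1-y^2)E_P\,dx+2mE_z\,dy+\big(2PE_P^2-\tfrac12E_z^2\big)dP+4PE_PE_z\,dz.$$

So F is smooth in (x,y) and vanishes on y = ±1. On x = 1 it equals 2E − 2E₀, where E₀ = O(a) is the value of E at ρ = 0, z = ±m. In these coordinates,

$$g_W=e^{2F-2E}\Big[e^{4E-2F}\tfrac{x-1}{x+1}d\tau^2+m^2\tfrac{x+1}{x-1}dx^2+m^2(x+1)^2\Big(\tfrac{dy^2}{1-y^2}+e^{-2F}(1-y^2)d\phi^2\Big)\Big].$$

Here e^{4E−2F} − e^{4E₀} is a smooth multiple of x−1, and e^{−2F} − 1 is a smooth multiple of 1−y². Thus g_W extends smoothly over {0} × S² ⊂ ℝ² × S² when τ has period

$$\beta=8\pi m\,e^{-2E_0}=4\pi a\,(1+O(a)).$$

*Boundary data.* Choose

$$\rho_*\in[a^{-1/(4a)},\,a^{-1/a}],\qquad c=e^{-k_\infty}\rho_*^{-a^2}.$$

Then c → 1 uniformly as a → 0. The *block* is the compact Ricci-flat 4-manifold {ρ ≤ ρ_*} with metric ρ_*^{2a−2}g_W.

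By (13), its boundary metric is O(a¹⁰)-close in C² to a flat product of three circles. Its outward second fundamental form is O(a¹⁰)-close to a diagonal form. Norms here refer to the flat metric, and the model data are as follows.

| circle | length | principal curvature |
|---|---|---|
| φ | 2π | c(1−a) |
| τ | ℓ_τ = βρ_*^{2a−1} | ca |
| z | ℓ_z = (cρ_*)⁻¹ | c(a²−a) |

In fact the errors are O(ρ_*²e^{−ρ_*}).

### 7.2. The connecting piece

Let q = n−2 ≥ 2 and ω = e^{2πi/q}, and let S = ℂ∖{ω^j : j ∈ ℤ/q}. Fix a conformal metric g₀ on S, invariant under multiplication by ω, that equals ds² + dφ² on the ends. Here ζ − ω^j = ω^je^{s+iφ} with s → −∞ on the j-th *inner* end, and ζ = e^{s+iφ} with s → +∞ on the *outer* end.

Fix an invariant smooth function ξ equal to s² on the ends. Put T = a^{−1/2} and

$$f_j=\log|\zeta-\omega^j|,\qquad \eta=-3\sum_jf_j-\log(1+|\zeta|^2)-\xi/T .$$

For small a we have Δ₀η ≤ −1/T. On the ends this comes from the last term, and on the compact core it comes from the middle term.

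Let S_T be the compact surface obtained by cutting the ends at |s| = T. On each end, f_j and η + ξ/T are affine in s up to remainders that are O(e^{−|s|}) with all derivatives. Cut off these remainders between |s| = T−2 and |s| = T−1, using the same cutoff on every end, and keep the same names for the functions.

Near ∂S_T the functions now depend only on s. On S_T they are O(T), their first and second g₀-derivatives are O(1), and

$$|\Delta_0f_j|\le Ce^{-T},\qquad \Delta_0\eta\le-\frac1{2T}.$$

On the j-th inner boundary, ∂_sf_i = δ_{ij} and ∂_sη = −1. On the outer boundary, ∂_sf_i = 1 and ∂_sη = −(3q+4).

Let κ = 1/(6q+8), and define

$$u_j=c\big(af_j+(a^2-a)f_{j-1}\big)+\kappa a^2\eta,\qquad g_B=b^2e^{2\kappa\eta}|d\zeta|^2=e^{2\psi}g_0 .$$

Choose the constant b so that ψ = 0 on the inner boundaries. Note that |dψ|₀ ≤ C. On S_T × (ℝ/ℤ)^q, put

$$g_C=g_B+\ell^2\sum_je^{2u_j}dx_j^2,$$

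where the constant ℓ > 0 will be chosen below and does not affect the curvature.

*The metric g_C has Ric > 0.* Let u = ∑u_j = a²(c∑f_j + qκη). Its first and second g₀-derivatives are O(a²), while du_j = O(a). The Ricci tensor of this multiply warped product has no mixed terms and is diagonal on the fibre. For small a, on the base,

$$\mathrm{Ric}=-\kappa(\Delta_0\eta)\,g_0-\nabla_B^2u-\sum_jdu_j^2\ \ge\ \big(\tfrac\kappa2a^{1/2}-Ca^2\big)g_0>0 .$$

For the unit vector e_j along the j-th circle,

$$e^{2\psi}\,\mathrm{Ric}(e_j,e_j)=-\Delta_0u_j-\langle du_j,du\rangle_0\ \ge\ \tfrac\kappa2a^{5/2}-Ce^{-T}-Ca^3>0 .$$

*The outer boundary is a strictly convex flat torus.* Indeed, there ∂_sψ = 1/2 and ∂_su_j = (c − ½)a² > 0.

*The inner boundaries are flat.* On the j-th one, use the unit normal ∂_s, which points into the connecting piece. The principal curvatures are as follows.

| circle | principal curvature |
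|---|---|
| φ | 1−κ |
| x_j | ca − κa² |
| x_{j+1} | c(a²−a) − κa² |
| all other x_i | −κa² |

### 7.3. Gluing

To the j-th inner boundary we attach the product of a block with a flat T^{n−4}. We match φ with φ, τ/β with x_j, and z with x_{j+1}.

First we match the lengths. On this boundary, the ratio e^{u_j−u_{j+1}} is independent of j by symmetry. It is continuous in ρ_* and equals e^{O(aT)} = 1 + o(1). For the block,

$$\ell_\tau/\ell_z=\beta c\,\rho_*^{2a}.$$

This is asymptotic to 4πa^{1/2} at the lower end of the interval for ρ_*, and to 4π/a at the upper end. By the intermediate value theorem, some ρ_* makes the two ratios equal. Now choose ℓ so that both lengths agree, and choose the flat T^{n−4} to match the remaining circles.

Compare the two tables. For small a, each model principal curvature of the block exceeds the corresponding one in the second table by at least κa². This includes the zero curvatures along T^{n−4}. So the sum of the outward second fundamental forms is at least κa² − O(a¹⁰).

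Two small corrections remain. Fix a sufficiently small.

First, we make the attached Ricci-flat pieces Ricci positive. A compact connected manifold with nonempty boundary has a smooth function f without critical points. For large Λ, the function v = e^{Λf} satisfies (n−2)∇²v + (Δv)g > 0. If g is Ricci-flat, then

$$\mathrm{Ric}(e^{-2\epsilon v}g)=\epsilon\big((n-2)\nabla^2v+(\Delta v)g\big)+O(\epsilon^2)>0$$

for small ϵ > 0. Take ϵ so small that the boundary data still differ from the model by O(a¹⁰).

Second, we make the boundaries exactly isometric. On each inner collar −T ≤ s ≤ −T+1, add to g_C the difference of the two boundary metrics, multiplied by a fixed cutoff in s+T that equals 1 near the boundary. This perturbation has C² norm O(a¹⁰) with respect to g_C.

On these collars, g_C has uniformly bounded curvature and Ric ≥ C⁻¹a^{5/2}g_C. So the Ricci curvature stays positive, and the sum of the second fundamental forms stays positive definite.

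Apply (F5) along the q inner boundaries. The result is a compact manifold with Ric > 0 whose only boundary is the strictly convex flat outer torus. This proves Proposition 9 and Theorem 3. ∎
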